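\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\begin{document}

\title{Contact surgery and Liouville domains in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact connected almost-complex $6$--manifold with non-empty boundary is a Liouville domain. There is no condition on the fundamental group or on the number of boundary components. More generally, we prove the existence $h$--principle for $6$--dimensional Liouville cobordisms with an arbitrary prescribed concave boundary.
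\end{abstract}

\maketitle

\section{Introduction}

Eliashberg \cite{El} showed that a compact almost-complex manifold of dimension $2n\geq 6$ is a Weinstein domain as soon as it can be built from handles of index at most $n$. McDuff \cite{McD} then found that Liouville domains need not obey this bound on the index, and can even have disconnected boundary. This left the problem of deciding which manifolds are Liouville domains. We solve it in dimension six.

\begin{theorem}\label{main}
Let $W$ be a compact connected $6$--dimensional cobordism with $\partial_+W\neq\emptyset$. Let $\xi$ be any contact structure on $\partial_-W$, which may be empty, and let $J$ be an almost-complex structure on $W$ compatible with the symplectization of $\xi$ near $\partial_-W$. Then $W$ is a Liouville cobordism with concave boundary $(\partial_-W,\xi)$ whose almost-complex structure is homotopic to $J$ relative to $\partial_-W$.
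\end{theorem}

All contact structures are co-oriented. An oriented $6$--manifold is almost-complex exactly when $w_2$ has an integral lift, so we obtain the following characterization.

\begin{cor}\label{domains}
A compact connected oriented $6$--manifold with non-empty boundary is a Liouville domain if and only if $w_2$ is the reduction of an integral class.
\end{cor}

Examples are the complement of any positive number of balls in $T^6$, $\C P^3$ or any other closed almost-complex $6$--manifold, and $Y\times[0,1]$ for every closed almost-contact $5$--manifold $Y$.

\begin{remark}
The closest earlier result is due to Eliashberg and Murphy \cite{EM}. They prove the analogue of Theorem~\ref{main} in all dimensions above four, with both contact boundaries prescribed, when the concave boundary is non-empty and overtwisted. Such a boundary cannot be filled, so their theorem does not produce Liouville domains. In our setting the convex boundary cannot be prescribed, since Liouville fillings of the standard sphere are diffeomorphic to the ball \cite{McD}. Theorem~\ref{main} fails in dimension four, for instance for $S^3\times[0,1]$.

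Liouville domains with handles above the middle dimension have been constructed from Lie groups \cite{McD,Ge94,MNW} and from hyperbolic dynamics and foliations \cite{Mi,Hu,Ma,Ho}. In those constructions the geometry dictates the manifold.
\end{remark}

\begin{remark}
Our starting point is the idea that Conway and Etnyre \cite{CoE} used to construct symplectic caps; see also Lazarev \cite{La}. A $(+1)$--surgery on a loose Legendrian sphere makes a contact manifold $Y$ overtwisted. One applies the overtwisted $h$--principle there, and returns to $Y$ by a Weinstein handle on the dual sphere $\Lambda$.

We use the $h$--principle to place the attaching region of a handle of index four or five. Unlike the Legendrian spheres in \cite{CoE}, this region is too large to miss $\Lambda$ by general position. So we choose the ``handle'' after seeing how $\Lambda$ crosses the region, and make it large enough that $\Lambda$ still bounds a Lagrangian disk. Its core is no longer a disk, but a foliated manifold that we call a wall. We then check that the wall fits smoothly inside the handle we wanted.
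\end{remark}

Dimension six enters mainly in this last step, where we use that simply connected spin $5$--manifolds embed in $S^6$. Our argument does not answer the following question.

\begin{question}
Does Theorem~\ref{main} hold in every even dimension above six?
\end{question}

\section{Background}

\subsection{Liouville cobordisms}
A {\em Liouville cobordism} is a compact manifold $X$ with a $1$--form $\lambda$ such that $d\lambda$ is symplectic and the dual vector field $Z$ points in along $\partial_-X$ and out along $\partial_+X$. It is a {\em Liouville domain} if $\partial_-X=\emptyset$.

A {\em piece} is a compact exact symplectic manifold $H$ with corners such that $Z$ points in along one face $\partial_-H$ and out along the others. Given a contact embedding of $\partial_-H$ in the convex boundary of a cobordism or of another piece, we can attach $H$ after scaling its form and adding a collar. Rounding corners keeps $Z$ transverse to the boundary \cite[Section~2]{EM}.

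For Liouville domains $P\subset\operatorname{int}P^+$ of equal dimension, write $P\prec P^+$ if the form on $P^+$ is homotopic, through Liouville structures, to one that restricts to a constant multiple of the form on $P$. An exact symplectic embedding of a rescaled copy of $P$ gives $P\prec P^+$, and the relation is transitive.

\begin{theorem}[Eliashberg 1990, \cite{El,CE}]\label{weinstein}
Theorem~\ref{main} holds if $W$ is built on $\partial_-W$ from handles of index at most $3$.
\end{theorem}

Suppose the boundary of a compact manifold $L$ is identified with a Legendrian submanifold of $\partial_+X$. One can attach a neighborhood of the zero section of $T^*L$ so that $\lambda$ vanishes on $L$ \cite{EGL}. This {\em cotangent handle} is a Weinstein cobordism with one $j$--handle for each $j$--handle of $(L,\partial L)$. For disks there is a standard converse.

\begin{lemma}\label{disk}
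Let $X$ be a Liouville cobordism from $Y$, and let $\Delta\subset X$ be a Lagrangian disk with $\lambda|_\Delta=0$ and Legendrian boundary $\Lambda\subset Y$. Then the complement of a regular neighborhood of $Y\cup\Delta$ is a Liouville cobordism from the Legendrian surgery on $\Lambda$ to $\partial_+X$.
\end{lemma}
\begin{proof}
Let $C$ be the Weinstein cobordism of the surgery, and complete the negative ends of $C$ and $X$. The Lagrangian neighborhood theorem extends the identity of these ends to a symplectomorphism between neighborhoods of the core and of $\Delta$. The backward Liouville flow shrinks $C$ into this neighborhood. The two primitives differ by a closed form that vanishes on the negative end. Since $H^1(\Delta,\partial\Delta)=0$, it can be removed by an exact modification of $\lambda$ near $\Delta$.
\end{proof}

We also need the following fact about Stein manifolds. Our convention is $d^c\phi=d\phi\circ J$, so that a strictly plurisubharmonic function $\phi$ has Liouville form $-d^c\phi$ and Liouville field $\nabla\phi$.

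\begin{theorem}[Eliashberg and Gromov 1991, \cite{EG,CE}]\label{EG}
Let $\phi_0,\phi_1$ be exhausting strictly plurisubharmonic functions on a complex manifold. After rescaling, each sublevel set of $\phi_0$ has an exact symplectic embedding, isotopic to the inclusion, into some sublevel set of $\phi_1$.
\end{theorem}

\subsection{Almost-complex structures}
We have $SO(6)/U(3)=\C P^3$. Hence two almost-complex structures on a $6$--manifold, or two almost-contact structures on a $5$--manifold, are homotopic exactly when a difference class in $H^2$ vanishes. Twice this class is the difference of the first Chern classes. The same holds relative to a subcomplex. By a {\em complex volume form} we mean a trivialization of the canonical bundle, up to homotopy. These facts give the following lemma.

\begin{lemma}\label{formal}
Let $X$ be obtained from $Y\times[0,1]$ by attaching a $6$--manifold $X'$ along $O\subset Y$, with $H_1(X',O)=0$. Suppose two almost-complex structures on $X$ agree on $Y\times[0,1]$, and some complex volume form on $O$ extends over $X'$ for both. Then they are homotopic relative to $Y$.\qed
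\end{lemma}

A complex volume form determines a spin structure. It also gives each oriented Lagrangian or Legendrian submanifold a phase map to $S^1$, and we call the submanifold {\em graded} if this map is null-homotopic. The form extends over any oriented cotangent handle attached along a graded Legendrian.

\subsection{Overtwisted contact structures}
We use two results.

\begin{theorem}[Borman, Eliashberg, and Murphy 2015, {\cite[Corollary 1.4]{BEM}}]\label{BEM}
Let $(O,\xi)$ be connected and overtwisted. Let $N\subset \operatorname{int}O$ be a compact submanifold of codimension zero, with a contact structure homotopic to $\xi|_N$ through almost-contact structures. Then the inclusion of $N$ is isotopic to a contact embedding.
\end{theorem}

\begin{theorem}[Casals, Murphy, and Presas 2019, \cite{CMP}]\label{CMP}
The result of $(+1)$--surgery on a loose Legendrian sphere is overtwisted.
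\end{theorem}

\subsection{Smooth handles}
The next theorem lets us bound the indices of handles by homotopy theory.

\begin{theorem}[Wall 1971, \cite{Wa}]\label{wall}
If $V$ is a $6$--dimensional cobordism and $(V,\partial_+V)$ is $r$--connected, with $r\leq 2$, then $V$ is built on $\partial_-V$ from handles of index at most $5-r$.
\end{theorem}

The following lemma is a form of van Kampen's embedding argument.

\begin{lemma}\label{embed}
Let $V$ be a connected spin $6$--manifold with fundamental group $\pi$, and let $S\subset\partial V$ be compact of codimension zero. Let $K$ be obtained from $S\times[0,1]$ by attaching handles of index at most $3$. Suppose that the spin structure on $S$ and the inclusion $S\to V$ both extend over $K$, and that $H^3(K,S;\Z[\pi])=0$. Then $K$ embeds in $V$ relative to $S$, and $V\setminus K\to V$ is an isomorphism on $\pi_1$ and $\pi_2$.
\end{lemma}
\begin{proof}
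Since $\pi_2(SO(6))=0$, the map $K\to V$ is covered by an isomorphism of tangent bundles, and so is homotopic to an immersion. Generically the only double points of the spine are finitely many intersections of $3$--cells.

Tube a $3$--cell $e$ to the meridian $3$--sphere of a $2$--cell $c$, along a path of our choice. This changes the equivariant intersection number of $e$ with each $3$--cell $e'$ by the corresponding translate of $\langle\partial e',c\rangle$. For $e'=e$ it changes the self-intersection number by the class of the same element. By hypothesis, for each $e'$ some $2$--cochain takes the value $1$ on $\partial e'$ and $0$ on the boundaries of the other $3$--cells. So these moves make all intersection and self-intersection numbers zero, and the Whitney trick gives an embedding.

The statement about $\pi_1$ is general position. The statement about $\pi_2$ follows from $H_j(V,V\setminus K;\Z[\pi])\cong H^{6-j}(K,S;\Z[\pi])=0$ for $j=2,3$.
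\end{proof}

\section{Walls}

\subsection{Sockets}
Let $(P,\lambda_P)$ be a Liouville domain. Let $U_P$ be $P\times[-1,1]_u$ with rounded corners, and put $\Sigma_P=\partial U_P$. On $U_P\times\R_p$ we use the Liouville form
\begin{equation}\label{model}
\lambda_P+\tfrac12(p\,du-u\,dp),
\end{equation}
which is a contact form on $\Sigma_P\times\R$.

\begin{definition}
A {\em $P$--socket} in a contact manifold is an embedding of $\Sigma_P$ as a hypersurface on which some contact form restricts to $\lambda_P$.
\end{definition}

These are the convex hypersurfaces that appear in Avdek's Liouville connected sum \cite{Av}. The restriction of a contact form to a closed hypersurface determines the germ of the contact structure \cite[Theorem 2.5.23]{Ge}. So a socket has a neighborhood $\Sigma_P\times[-\delta,\delta]$ modeled on \eqref{model}.

\begin{lemma}\label{enlarge}
If $P\prec P^+$, then one can attach a piece diffeomorphic to $(U_{P^+}\setminus U_P)\times[-\delta,\delta]$ along any $P$--socket, so that $\Sigma_{P^+}\times\{0\}$ is isotopic, in a small neighborhood of itself, to a $P^+$--socket.
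\end{lemma}
\begin{proof}
Use a longer $u$--interval for $U_{P^+}$ than for $U_P$. If the form on $P^+$ restricts to that on $P$, then \eqref{model} defines the piece. It remains to treat a homotopy $\lambda_t$ of Liouville structures on $P^+$. The forms $\lambda_t-u\,dp$ are $\R$--invariant contact forms on $\Sigma_{P^+}\times\R$, so Gray's theorem gives a socket for $\lambda_1$ in a bounded part of the model for $\lambda_0$. By flowing along a cut-off of the contact vector field $\partial_p$, any bounded part embeds in any neighborhood of $\Sigma_{P^+}\times\{0\}$.
\end{proof}

\begin{definition}
A {\em wall} is a closed connected manifold $M^{2m+1}$ with $1$--forms $\alpha$ and $\beta$ such that
\begin{enumerate}
\item $\beta$ is nowhere zero and $d\beta=\eta\wedge\beta$ for some $\eta$,
\item $d\alpha$ is symplectic on the leaves of $\ker\beta$, and
\item the leafwise Liouville field $v$ of $\alpha$ satisfies $\eta(v)<\frac12$.
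\end{enumerate}
A {\em leafwise domain} is a compact domain in a leaf along whose boundary $v$ points outward. It is a Liouville domain with the form $\alpha$.
\end{definition}

The product of a wall with an interval is a Liouville domain, as in \cite{Mi,MNW,Ma}. We need a relative version of this.

\begin{lemma}\label{attach}
Let $P$ be a leafwise domain in a wall $M$, and regard $U_P$ as a thin thickening of $P$ in $M$. Then a piece diffeomorphic to $(M\setminus \operatorname{int}U_P)\times[-1,1]$ can be attached along any $P$--socket.
\end{lemma}
\begin{proof}
On $M\times\R_p$ let $\lambda=\alpha+p\beta$. Then $(d\lambda)^{m+1}=(m+1)\,dp\wedge\beta\wedge(d\alpha)^m\neq 0$. On a level set of $p$ we have
\[
\lambda\wedge(d\lambda)^m=\alpha\wedge(d\alpha)^m+p\,(1-\eta(v))\,\beta\wedge(d\alpha)^m .
\]
Thus $Z(p)=(1-\eta(v))p+O(1)$.

Choose product coordinates near $P$, with transverse coordinate $u$, so that the leaf is $u=0$ and $du=\beta$ along it. Let $b$ be a function on the leaf, supported near $P$, with $0\leq b\leq\frac12-\eta(v)$ and with equality on the right on a neighborhood of $P$. Let $\chi$ be a cut-off function equal to $1$ on $[-2,2]$ with $u\chi'(u)\leq0$. Put
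\[
\lambda_\epsilon=\lambda-d(pg),\qquad g=b\,u\,\chi(u/\epsilon).
\]
This changes $Z(p)$ by $-p\,dg(R)$, where $R$ spans the kernel of $d\lambda$ on the level set and $\beta(R)=1$. For bounded $p$ we have $dg(R)\leq b+O(\epsilon)$. So if $T$ is large and then $\epsilon$ is small, the Liouville field of $\lambda_\epsilon$ points out of $M\times[-T,T]$.

Now set $u=\epsilon u'$ and $p=p'/\epsilon$. On $|u'|\leq2$, $|p'|\leq1$ the forms $\lambda_\epsilon$ converge smoothly to
\[
\lambda_0=\alpha|_{u=0}+p'(du'-u'\eta)-d(b\,p'u').
\]
Along $p'=0$ and near $P$, the Liouville field of $\lambda_0$ is
\[
v+(\eta(v)+b)u'\partial_{u'}=v+\tfrac12u'\partial_{u'}.
\]
It is transverse to $\Sigma_P$, formed using the coordinate $u'$, and $\lambda_0$ restricts to $\alpha|_P$ on $\Sigma_P\times\{0\}$. Hence $(\Sigma_P\times[-\delta,\delta],\ker\lambda_0)$ embeds as a neighborhood of the given socket, for some $\delta>0$. By Gray's theorem so does $(\Sigma_P\times[-\delta/2,\delta/2],\ker\lambda_\epsilon)$ for small $\epsilon$. Once $\epsilon T<\delta/2$, this contains the concave face of $(M\setminus\operatorname{int}U_P)\times[-T,T]$.
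\end{proof}

\subsection{Three-dimensional walls}
We next construct walls that contain a given Liouville domain and have simple topology.

\begin{proposition}\label{wall3}
Let $F$ be a connected Liouville surface with a framing. There is a $3$--dimensional wall $M$ with a leafwise domain $F^+\succ F$ such that
\begin{enumerate}
\item the framing of $F$ extends to a framing of $\ker\beta$, and
\item $M$ is a homology sphere, and it embeds in $S^5$ with complement homotopy equivalent to a circle.
\end{enumerate}
\end{proposition}
\begin{proof}
The Brieskorn sphere $M_0=\Sigma(2,3,13)$ bounds a contractible manifold \cite{AK} and covers the unit tangent bundle of a hyperbolic orbifold \cite{Mil}. On the unit tangent bundle $\mathbb H\times S^1_\vartheta$ of the hyperbolic plane, let $\beta=e^h d\vartheta$, where $e^h$ is the Poisson kernel. Let $\alpha=d^ch$ on the leaves $\mathbb H\times\{\vartheta\}$. These data are invariant, $d\alpha$ is the area form, and $\eta(v)=v(h)=-1$. So $M_0$ is a wall.

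Take a neighborhood $D^2\times S^1$ of a regular fiber, with $h=0$ on the fiber. Choose a second leafwise coordinate $k$ that vanishes on the fiber and has $v(k)=0$. With $\chi$ as above, replace $h$ by $(1-\chi(h/\epsilon)\chi(k/\epsilon))h$ in the formula for $\beta$. We still have $\eta(v)\leq0$, and now $\beta=d\vartheta$ near the fiber. There condition (3) holds for any $\alpha$, so we may make $\alpha$ radial on the disks of a smaller solid torus.

Let $K$ be a connected sum of $g$ square knots. It is fibered and slice. Replace the small solid torus by the exterior of $K$, so that the disks are replaced by the fibers $F^+$. Extend $\beta$ as $d\vartheta$, and $\alpha$ as a fiberwise Liouville form. The result $M$ is a wall and a homology sphere. In particular $\ker\beta$ is trivial.

Framings of a surface of genus at least two with connected boundary are classified up to diffeomorphism by the Arf invariant \cite{Ka}. So for large $g$ we obtain the framed surface $F^+$ by attaching framed $1$--handles to $F$. Liouville structures on an oriented surface form a convex set, and therefore $F\prec F^+$.

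Since $K$ is slice, $M$ is homology cobordant to $M_0$, and so it bounds an acyclic manifold $B$. The double of $B$ is a homology $4$--sphere. It bounds a contractible manifold \cite{Ke}, whose double is $S^5$. Then $S^5\setminus M$ consists of two contractible spaces glued along two copies of $\operatorname{int}B$. It has fundamental group $\Z$ and acyclic universal cover.
\end{proof}

\subsection{Five-dimensional walls}
These walls will be complete intersections in a solvmanifold of the kind used in \cite{Ge94,MNW}. We insert a given domain by algebraic approximation, in the spirit of Lisca and Mati\'c \cite{LM}. The first lemma follows Forstneri\v c and Slapar \cite{FS}.

\begin{lemma}\label{thin}
Let $P$ be a $4$--dimensional Weinstein domain, $c\in H^1(P;\Z)$ and $a>0$. Then $P$ is Weinstein homotopic to a Stein domain on which $c$ is represented by a holomorphic map $\tau$ to $\{|\im\tau|<a\}\subset\C/\Z$.
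\end{lemma}
\begin{proof}
Suppose this has been done on the union $P'$ of the first few handles. Eliashberg's construction \cite[Chapters 8 and 13]{CE} extends the complex structure over the next handle so that its core $\Delta$ is totally real. It also gives arbitrarily small Stein neighborhoods of $P'\cup\Delta$ that realize the handle attachment. There is no framing obstruction, because the handle is already Weinstein. Extend $\tau$ smoothly over $\Delta$, in the class $c$ and with values in the annulus. By Mergelyan's theorem \cite[Theorem 3.2]{Fo}, $e^{2\pi i\tau}$ is uniformly approximated on $P'\cup\Delta$ by a function holomorphic near this set. Now take the neighborhood small enough.
\end{proof}

\begin{proposition}\label{wall5}
For $j=1,\dots,15$, let $P_j$ be a $4$--dimensional Weinstein domain, possibly disconnected, with a complex volume form $\kappa_j$ and a class $c_j\in H^1(P_j;\Z)$. There is a $5$--dimensional wall $M$ with disjoint leafwise domains $P_j^+\succ P_j$ such that
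\begin{enumerate}
\item the $\kappa_j$ extend to a complex volume form on $\ker\beta$, and
\item any loops $\gamma_j\subset P_j$ with $c_j(\gamma_j)=1$ together normally generate $\pi_1(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: an ambient wall.}
Let $\mathcal O$ be the ring of integers of $\Q(\sqrt2,\sqrt3,\sqrt5,\sqrt7)$. Let $u_1,\dots,u_{15}$ be the squares of the fundamental units of its fifteen quadratic subfields. Their logarithmic embeddings are multiples of the distinct non-trivial characters of the Galois group, so they generate a group $\mathcal U\cong\Z^{15}$. Through the sixteen real embeddings, $\Pi=\mathcal O\rtimes\mathcal U$ acts by affine maps on $\R\times\mathbb H^{15}$, with quotient a closed manifold $M_{15}$. For the unit $u=(3+\sqrt5)/2$, the element $u-1$ is again a unit. Hence the $u_j$ normally generate $\Pi$.

Write $x$ for the coordinate on $\R$ and $\zeta_1,\dots,\zeta_{15}$ for those on the upper half planes. Put
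\[
\phi=-\sum\log\im\zeta_i,\qquad \beta=e^{-\phi}dx,\qquad \alpha=-d^c\phi .
\]
The forms $\alpha$ and $\beta$ descend to $M_{15}$, and $\eta=-d\phi$. On any complex submanifold of a leaf, $v$ is the gradient of $\phi$, so $\eta(v)\leq0$. Thus a closed connected submanifold that is transverse to the leaves and meets them in complex submanifolds is a wall. So is any $C^1$--close submanifold.

The complexified normal bundle of the foliation is topologically trivial. It is a CR line bundle, and the metric $|\beta|$ has positive curvature along the leaves. Ohsawa and Sibony \cite{OS} show that, on a compact Levi-flat manifold, high powers of such a bundle give CR embeddings of any prescribed finite smoothness into projective space. Fix such an embedding $M_{15}\subset\C P^N$ of class $C^4$.

{\bf Step 2: coordinates near a loop.}
The leaf $x=0$ is $\mathbb H^{15}/\mathcal U$. Put $\zeta_i=\sqrt{-1}\,e^{\nu_i}$. Then $u_j$ acts as translation by $le$, where $l>0$ and $e\in\{\pm1\}^{15}$ depend on $j$. At least seven entries of $e$ equal $+1$, say the first seven. We use coordinates
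\[
\nu=\nu^0+l\tau e+z,\qquad \tau\in\C/\Z,\qquad z_1+\dots+z_7=0,
\]
near the circle $\{z=0,\ \im\tau=0\}$, which represents $u_j$. The real vectors $\nu^0$ are chosen so that the fifteen circles are disjoint. Write $s=\im\tau$ and $w=e^{2\pi i\tau}$.

Fix disjoint coordinate tubes around the circles, inside an affine chart of $\C P^N$. A union of smooth circles is rationally convex \cite[Section 1.6]{St}, so it has arbitrarily small neighborhoods that are rational polyhedra. Apply Cartan's extension theorem and the Oka--Weil theorem to one of these. We find $a>0$ such that every holomorphic function on the union of the tubes is a uniform limit, on the smaller tubes $\{|s|\leq2a,\ |z|\leq a\}$, of rational functions without poles there. We also require $2la<\pi/4$.

Let $E\cong\C^6$ be the subspace $z_8=\dots=z_{15}=0$. For $z\in E$ we have $\phi=\psi-\mu\re\tau+\mathrm{const}$, where $\mu$ is a constant and $\psi=-\sum\log\cos\im\nu_i$. Moreover
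\begin{equation}\label{expand}
\psi(\tau,\epsilon z)=-15\log\cos ls+\epsilon^2h(s)\varrho(z)+O(\epsilon^3),
\end{equation}
where $h=\frac12\sec^2ls$ and $\varrho=|\im z|^2$.

{\bf Step 3: a local model containing $P_j$.}
Give $P_j$ the Stein structure and the map $\tau$ of Lemma~\ref{thin}. Together with a proper holomorphic embedding in $E$, this makes $\operatorname{int}P_j$ a closed submanifold $S$ of $\C^*_w\times E$, lying in $|s|<a$. By Theorem~\ref{EG}, $P_j\prec S_r=S\cap\{|z|\leq r\}$ for a large regular value $r$.

The conormal bundle of $S$ has a trivialization that induces $\kappa_j$, because $S$ has the homotopy type of a $2$--complex. By the Oka--Grauert principle and Cartan's Theorem~B, we may take it to be $df_1,\dots,df_5$ for holomorphic functions $f_i$ on $\C^*\times E$ that vanish on $S$. Approximate these by Laurent polynomials, clear denominators, and perturb to generic polynomials of a common degree. We get a smooth affine surface $S'\subset\C\times E$ containing a copy of $S_r$.

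By genericity, $w|_{S'}$ has finitely many critical values, and the closures of its fibers meet the hyperplane at infinity transversely in a fixed finite set of non-real points. So, for $|s|\leq 2a$ and $|z|$ large, the following hold. The function $\varrho$ is comparable to $|z|^2$. Its gradient $\nabla\varrho$ along the fibers, for the form $-dd^c\varrho$, has length comparable to $|z|$. Finally, $\partial_w$ has a bounded lift to $S'$.

Increase $a$ slightly so that no critical value has $|s|=a$. For large $R$, let $\rho$ be a regularized maximum of $s^2-a^2$ and $\varrho-R$, and put $P_j^+=S'\cap\{\rho\leq0\}$. Place $P^+_j$ in the $j$th tube by $(\tau,z)\mapsto(\tau,\epsilon z)$.

We claim that $v$ points out of $P_j^+$ for small $\epsilon$. Near $\partial P_j^+$ the map $\tau$ is a submersion, and by \eqref{expand} the field $v$ has a limit there as $\epsilon\to0$. The projection $v_0$ of the limit to $\C/\Z$ is the Liouville field of $-\mu\re\tau-15\log\cos ls$. Hence
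\[
v_0(s)=\frac{\sin ls\cos ls}{l},
\]
which is outward along $|s|=a$. The vertical part of the limit is determined by requiring $-dd^c(h\varrho)(v,\cdot)=-d^c(h\varrho)$ on the fibers. Expanding this equation, the limit is the sum of a bounded lift of $v_0$, a bounded vertical field, a multiple of $J\nabla\varrho$, and
\[
(1-v_0(\log h))\nabla\varrho=\cos(2ls)\nabla\varrho.
\]
So in the limit $v(\varrho)=\cos(2ls)|\nabla\varrho|^2+O(|z|)$. This is positive near $\varrho=R$ when $R$ is large, which proves the claim.

The same computation with $\mu=0$ shows that $\nabla\psi$ points outward. Let $k$ be a convex non-decreasing function that vanishes on $(-\infty,0]$ and tends to infinity at a small number $\rho_0>0$. On $\{\rho<\rho_0\}$, the exhausting strictly plurisubharmonic function $\psi+k(\rho)$ has no critical points outside $P_j^+$. Another such function is $|z|^2+\epsilon's^2+k(\rho)$. For small $\epsilon'$, a small perturbation of $S_r$ is a union of components of one of its sublevel sets. Theorem~\ref{EG} now embeds a rescaled $S_r$ exactly in $(P_j^+,-d^c\psi)$. As $\alpha+d^c\psi$ is a constant multiple of $ds$, we conclude that $P_j\prec(P_j^+,\alpha)$.

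{\bf Step 4: cutting down.}
In each tube, $P_j^+$ is cut out transversely by thirteen holomorphic functions, namely the five rescaled equations of $S'$ and $z_8,\dots,z_{15}$. Approximate these, in all tubes at once, by rational functions. Let $F_1,\dots,F_{13}$ be generic perturbations of the homogenized numerators, and put $M_{n-1}=M_n\cap\{F_{16-n}=0\}$ for $n=15,\dots,3$.

The vanishing of a polynomial and of its leafwise derivative at a point of $M_n$ imposes $2n+2$ real conditions, while $\dim M_n=2n+1$. So each intersection is transverse along the leaves. The function $-\log\|F_{16-n}\|^2$ exhausts $M_n\setminus M_{n-1}$ and is strictly plurisubharmonic on the leaves. A Morse perturbation of it therefore has indices at most $n+1$. It follows that $M_n$ is obtained from $M_{n-1}$ by attaching cells of dimension at least $n\geq3$. Thus $M_2$ is connected and $\pi_1(M_2)=\Pi$.

Let $M$ be a smooth submanifold $C^2$--close to $M_2$. It is a wall, and it contains small perturbations of the $P_j^+$ as leafwise domains. The loop $\gamma_j$ represents $u_j$, which proves (2).

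The tangent bundle of the leaves of $M_{15}$ is trivial, and so is the restriction of the hyperplane bundle. Hence the equations $F_i$ give a complex volume form on the leaves of $M$. On $P_j$ it differs from $\kappa_j$ by a map to $\C^*$ that extends over the $j$th tube, that is, by a multiple of $c_j$. A class in $H^1(M)=\operatorname{Hom}(\mathcal U,\Z)$ corrects all fifteen differences. This proves (1).
\end{proof}

\section{Liouville cobordisms}

The next lemma is our version of the argument of \cite[Section 4]{CoE}. It lets us prescribe the contact structure on a region, provided that we later find a Lagrangian disk.

\begin{lemma}\label{key}
Let $O$ be a compact connected domain in a closed contact $5$--manifold $(Y,\xi)$, with a complex volume form $\kappa$. Let $N\subset\operatorname{int}O$ be a compact domain with a contact structure homotopic to $\xi|_N$ through almost-contact structures. Let $k$ be $1$ or $2$. Attach smooth trivial $2$--handles $h_1,\dots,h_k$ to $Y\times[0,1]$ in disjoint balls of $O\setminus N$, turning $Y$ into $Y_1$ and $O$ into $O_1=O\#k(S^2\times S^3)$.

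Then $Y_1$ has a contact structure equal to $\xi$ outside $O_1$ and to the given structure on $N$, a complex volume form $\kappa_1$ on $O_1$, and a Legendrian sphere $\Lambda\subset O_1$, with the following properties.
\begin{enumerate}
\item $\Lambda$ is smoothly isotopic in $O_1$ to a sphere that meets the belt sphere of each $h_i$ transversely in one point.
\item Let $X_1$ be a Liouville cobordism from $Y_1$, built by attachments in $O_1$, over which $\kappa_1$ extends. Suppose that $\Lambda$ bounds a Lagrangian disk in $X_1$ on which $\lambda$ vanishes. Then
\[
X=(Y\times[0,1])\cup h_1\cup\dots\cup h_k\cup X_1
\]
is a Liouville cobordism from $(Y,\xi)$ to $\partial_+X_1$. The form $\kappa$ extends over the part of $X$ above $O$, and agrees with $\kappa_1$ along the convex boundary.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a ball $B\subset O$ containing the $k$ balls. After an isotopy it is a Darboux ball. If $k=1$, let $C$ be the trivial cobordism on $Y$. If $k=2$, let $C$ be obtained by attaching a trivial Weinstein $2$--handle with $c_1=0$ in $B$.

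Perform $(+1)$--surgery on a small loose Legendrian sphere in the part of $\partial_+C$ above $B$, and let $\Lambda$ be the dual sphere. Smoothly, this amounts to inserting a canceling $2$--handle and $3$--handle at the top of $C$ and passing to the level between them. The $3$--handle is the Weinstein handle on $\Lambda$. When $k=2$, slide one $2$--handle over the other, so that $\Lambda$ runs once over each. We may then identify the $2$--handles with the $h_i$, and the middle level with $Y_1$.

The first Chern class vanishes on the new spheres, so $\kappa|_{O\setminus B}$ extends to a form $\kappa_1$ on $O_1$. By Theorem~\ref{CMP}, $O_1$ is overtwisted. By Theorem~\ref{BEM}, an isotopy of $O_1$ makes the contact structure equal to the given one on $N$. We carry $\Lambda$ and $\kappa_1$ along. This proves (1).

For (2), Lemma~\ref{disk} splits $X_1$ into the handle on $\Lambda$ and a Liouville cobordism $V$ from $\partial_+C$. The union of $Y\times[0,1]$, the $h_i$ and the handle on $\Lambda$ is diffeomorphic to $C$ relative to both ends. So $X\cong C\cup V$ is a Liouville cobordism. The extension of $\kappa$ over $C$ and the extension of $\kappa_1$ over $V$ agree on $O\setminus B$. This set carries the first homology of the part of $\partial_+C$ above $O$, so the two extensions fit together.
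\end{proof}

We will put $\Lambda$ in standard position along a closed submanifold $Q=\{p_1=\dots=p_k=0\}$, where $k$ is $1$ or $2$. In both cases the contact Hamiltonians $\sum g_ip_i$ generate flows that preserve $Q$. Away from the singular set, they realize every vector field tangent to the $k$--dimensional characteristic foliation of $Q$. We call such an isotopy a {\em slide}.

\begin{lemma}\label{straight}
Suppose that part of the contact manifold is a neighborhood of $\Gamma\times\{0\}$ in $\Gamma\times\R^k_u\times\R^k_p$, with a contact form invariant under $(u,p)\mapsto(cu,p/c)$. Let $\Lambda$ be a closed Legendrian that is transverse to $Q$, with $\Lambda\cap Q=\ell\times\{0\}$ for some $\ell\subset\Gamma$. After a contact isotopy preserving $Q$, we have $\Lambda=\ell\times\{0\}\times\R^k_p$ near $Q$.
\end{lemma}
\begin{proof}
Parametrize $\Lambda$ near $\ell$ as $(y(q,p),u(q,p),p)$ with $q\in\ell$. The Legendrians $(y(q,cp),cu(q,cp),p)$, for $c\in[0,1]$, form a smooth family joining $\Lambda$ to the product. The family is fixed along $p=0$. So its Hamiltonian has the form $\sum g_ip_i$ on each Legendrian, and we extend the $g_i$ with compact support.
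\end{proof}

\subsection{Handles of index four}

\begin{proposition}\label{four}
Theorem~\ref{main} holds if $W$ has a single handle, of index $4$.
\end{proposition}
\begin{proof}
Introduce a canceling $2$--handle and $3$--handle next to the $4$--handle, and attach the $2$--handle using Theorem~\ref{weinstein}. The two remaining handles are attached independently to one boundary component. By Asimov's lemma \cite{As} they form a round handle. So we may assume that $W=(Y\times[0,1])\cup R$, where $R=D^3\times D^2\times S^1$ is attached along $O=S^2\times D^2\times S^1$. Fix a complex volume form $\kappa$ on $R$.

Identify $S^2$ with $\Sigma_D$, where $D$ is the standard disk. Use coordinates $(p,r)$ on $D^2$ and $\theta$ on $S^1$, ordered to match the orientations. On $N=S^2\times[-\delta,\delta]^2\times S^1$ take the contact form
\[
\lambda_D+\tfrac12(p\,du-u\,dp)+r\,d\theta .
\]
Both this structure and $\xi|_N$ have $c_1=0$, and $H^2(N)$ is torsion-free, so they are homotopic. Apply Lemma~\ref{key} with $k=1$.

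{\bf Step 1: the position of $\Lambda$.}
Let $Q=\{p=r=0\}$. Away from the poles of $S^2$, its characteristic leaves are the products of the meridians with $S^1$. Generically $\Lambda$ meets $Q$ transversely in finitely many points that lie on distinct leaves. After a Legendrian isotopy we may assume there is at least one. The signed count is zero, since $\Lambda$ is homologous to a sphere disjoint from $N$.

The coordinate $\theta$ extends over $O_1$, and on the sphere $\Lambda$ it lifts to a real function $\tilde\theta$. Slide the intersection points so that $u=0$ and $\tilde\theta=0$ at each of them. By Lemma~\ref{straight}, after shrinking $\delta$, $\Lambda\cap N$ is a union of squares $\{y_i\}\times\{u=\theta=0\}\times[-\delta,\delta]^2$, for distinct points $y_i\in\partial D$.

{\bf Step 2: the Lagrangian disk.}
Match the $y_i$ in pairs of opposite sign, and attach a Weinstein $1$--handle to $D$ at each pair. Call the resulting surface $F$ and the cores $a_j$. Let $A=S^1\times[-\delta,\delta]$ with the form $r\,d\theta$. The piece $(U_F\setminus U_D)\times[-\delta,\delta]\times A$ has concave face $N$. It contains the Lagrangian boxes
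\[
a_j\times\{u=\theta=0\}\times[-\delta,\delta]^2,
\]
on which $\lambda$ vanishes. Together with the cylinder over $\Lambda$ in the collar of $Y_1$, they form a smooth oriented Lagrangian $\Delta_0$. Its upper boundary $\Lambda'$ is Legendrian.

On $N$, the form $\kappa_1$ is the product of a constant form and a framing of $A$. Extend the framing of $D$ over $F$, twisting along each $a_j$ so that $\Delta_0$ is graded. Let $M$ be the wall that Proposition~\ref{wall3} gives for this framed surface, and let $M^\circ$ be $M$ minus an open ball. Lemmas~\ref{enlarge} and~\ref{attach} enlarge $(U_F\setminus U_D)\times[-\delta,\delta]$ to a piece $H\cong M^\circ\times[-\delta,\delta]$, by attachments near $\Sigma_F\times\{0\}$. Attach $H\times A$ along $N$. It still contains the boxes, and $\kappa_1$ extends over it.

Identify $\Delta_0$ with a regular neighborhood in $D^3$ of the union of $\partial D^3$ and a trivial tangle. The complement is a handlebody $\Delta'$ with boundary $\Lambda'$. The angle $t=\arg(p+ir)$ extends over the summand $S^2\times S^3$ of $O_1$, and so is defined on $\Lambda'$. Its restriction to $\Lambda\setminus N$ extends over $\Delta'$ as the linking class of the tangle. We choose the framings of the arcs so that this extension agrees with $t$ on all of $\Lambda'$.

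Attach the cotangent handle of $\Delta'$ along $\Lambda'$. Now $\Lambda$ bounds the Lagrangian disk $\Delta_0\cup\Delta'$. So Lemma~\ref{key} gives a Liouville cobordism $X$ from $(Y,\xi)$, and $\kappa$ extends over its part above $O$.

{\bf Step 3: embedding $X$ in $W$.}
Smoothly, $X$ is obtained by attaching $M^\circ\times D^2\times S^1$ along $N$, and then a collection $K$ of handles of index $2$ and $3$. This collection consists of $h_1$ and the handles of $(\Delta',\partial\Delta')$.

By Proposition~\ref{wall3}, $M^\circ$ embeds properly in $D^3\times D^2$, with boundary $S^2\times\{0\}$ and complement a homotopy circle. Take a tubular neighborhood and multiply by $S^1$. This embeds $M^\circ\times D^2\times S^1$ in $R$. The complement $V$ deformation retracts to $\partial_+R=D^3\times\partial D^2\times S^1$, and $\pi=\pi_1(V)\cong\Z^2$ is detected by $t$ and $\theta$.

Let $S$ be the lower boundary of $V$. Both $t$ and $\theta$ extend over $K$, so $S\to V$ extends to $K$. The spin structures of $X$ and $R$ agree on $O$, hence on $S$, because $H^1(M^\circ;\Z/2)=0$. The image of $\pi_1(\Delta')$ in $\pi$ is exactly the subgroup generated by the $t$--circle, since the tangle is non-empty and $\tilde\theta$ extends over $\Delta'$. Therefore
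\[
H^3(\Delta',\partial\Delta';\Z[\pi])\cong H_0(\Delta';\Z[\pi])\cong\Z[\theta^{\pm1}].
\]
The group $H^3(K,S;\Z[\pi])$ is the quotient of this ring by the $\theta$--equivariant intersection number of $\Lambda$ with the belt sphere of $h_1$. That number is a unit by Lemma~\ref{key}(1). So the group vanishes, and Lemma~\ref{embed} embeds $K$ in $V$.

We now have $X\subset W$. By Lemma~\ref{formal}, the almost-complex structure of $X$ is homotopic to $J|_X$ relative to $Y$. The manifold $V\setminus K$ has fundamental group $\pi$ and trivial $\pi_2$, so $(W\setminus\operatorname{int}X,\partial_+W)$ is $2$--connected. Theorems~\ref{wall} and~\ref{weinstein} extend the Liouville structure over $W$.
\end{proof}

\subsection{Handles of index five}
We first turn a smooth hypersurface into a socket. Let $P'$ be $D^4$ or $S^1\times D^3$ with its standard Weinstein structure, so that $\Sigma_{P'}$ is $S^4$ or $S^1\times S^3$.

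\begin{lemma}\label{socket}
Let $O=\Sigma_{P'}\times[-1,1]_p$ be smoothly embedded in a closed contact $5$--manifold $Y$, and let $\kappa$ be a complex volume form on $O$. There are a Weinstein domain $P\supset P'$ with $H^1(P)\to H^1(P')$ onto, and a Liouville cobordism $X$ from $Y$, such that
\begin{enumerate}
\item smoothly, $X$ is obtained by attaching $(U_P\setminus U_{P'})\times[-\delta,\delta]$ along $\Sigma_{P'}\times[-\delta,\delta]$, and then collections $K_\pm$ of handles of index at most $3$, above $O$ and on the sides $\pm p>0$,
\item the integral groups $H_1$ and $H^3$ of $K_\pm$, relative to their attaching regions, vanish,
\item $\Sigma_P\times\{0\}$ is a $P$--socket in $\partial_+X$, and
\item $\kappa$ extends over the part of $X$ above $O$, and near the socket it is induced by a complex volume form on $P$.
\end{enumerate}
\end{lemma}
\begin{proof}
Give $N=\Sigma_{P'}\times[-\delta,\delta]$ the contact form \eqref{model}, using an identification that matches the orientations. Since $H^2(N)=0$, we may apply Lemma~\ref{key}. We take $k=2$, with one handle $h_\pm$ on each side of $N$.

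Let $\Gamma=\partial P'$. The hypersurface $Q=\Sigma_{P'}\times\{0\}$ contains two copies of the skeleton of $P'$, each of dimension at most one. Their complement is $\Gamma\times\R$, with characteristic lines $\{y\}\times\R$. Generically $\Lambda$ misses the skeleta and is transverse to $Q$.

The curves $\Lambda\cap Q$ are nowhere tangent to a characteristic line, because a Lagrangian plane containing that line is tangent to $Q$. So they project to an immersed Legendrian link $\ell\subset\Gamma$. Cut-off contact Hamiltonians of $\Gamma$ move the local branches independently, so we can make $\ell$ embedded. Slide the curves to $u=0$ and apply Lemma~\ref{straight}. After shrinking $\delta$ we have
\[
\Lambda\cap N=\ell\times\{0\}\times[-\delta,\delta].
\]

The link $\ell$ divides $\Lambda$ into parts $\Lambda_\pm$, both non-empty by Lemma~\ref{key}(1). Regard $\Lambda$ as $\partial D^3$. Push the interior of $\Lambda_+$ into $D^3$ and join its components by tubes. This gives a connected surface $L$ with boundary $\ell$. It divides $D^3$ into connected manifolds $\Delta_\pm$ with connected boundaries $\Lambda_\pm\cup L$.

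Let $P$ be $P'$ with the cotangent handle of $L$ attached along $\ell$. If $P'=S^1\times D^3$, the circle coordinate extends over $O_1$. It is then null-homotopic on $\ell\subset\Lambda$, and so extends over $L$. Thus $H^1(P)\to H^1(P')$ is onto.

Attach $(U_P\setminus U_{P'})\times[-\delta,\delta]$, with the form \eqref{model}, along $N$. The cylinder over $\Lambda$ and $L\times\{0\}\times[-\delta,\delta]$ form a Lagrangian $\Delta_0$ on which $\lambda$ vanishes. It is a regular neighborhood of $\Lambda\cup L$ in $D^3$. Since $H^1(N)=H^1(P')$, the form $\kappa_1|_N$ comes from $P'$. Extend it over $P$ so that $\Delta_0$ is graded.

Now attach the cotangent handles of $\Delta_\pm$ along the two upper boundary components of $\Delta_0$. Then $\Lambda$ bounds a Lagrangian disk, and Lemma~\ref{key} gives a cobordism $X$ satisfying (1), (3) and (4). Here $K_\pm$ consists of $h_\pm$ and the handles of $(\Delta_\pm,\partial\Delta_\pm)$.

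For (2), Alexander duality gives $H_1(\Delta_\pm,\partial\Delta_\pm)\cong H^2(\Delta_\pm)=0$. The group $H^3$ is the quotient of $H^3(\Delta_\pm,\partial\Delta_\pm)=\Z$ by the intersection number of $\Lambda$ with the belt sphere of $h_\pm$, and this number is $\pm1$.
\end{proof}

\begin{proposition}\label{five}
Theorem~\ref{main} holds if $W$ has a single handle, of index $5$.
\end{proposition}
\begin{proof}
Let the handle $D^5\times[-1,1]$ be attached along $O_0=S^4\times[-1,1]\subset Y$. Take also fifteen copies $B_j=S^3\times D^2\times[-1,1]$ of the disk cotangent bundle of $S^3$, and put $O_j=S^3\times\partial D^2\times[-1,1]\subset\partial B_j$. These copies will kill the fundamental group of the wall. The handle and the $B_j$ have unique complex volume forms.

Apply Lemma~\ref{socket} to $O_0,\dots,O_{15}$ in the convex boundary of $(Y\times[0,1])\sqcup\bigsqcup B_j$. We obtain sockets for Weinstein domains $P_0\supset P'_0=D^4$ and $P_j\supset P_j'=S^1\times D^3$, each with a complex volume form. For $j\geq1$ we also obtain a class $c_j\in H^1(P_j)$ equal to $1$ on the core $\gamma_j$ of $P_j'$.

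Apply Proposition~\ref{wall5} to $P_0\sqcup P_1,P_2,\dots,P_{15}$, with the zero class on $P_0$, to get a wall $M$. Attach it to the sockets by Lemmas~\ref{enlarge} and~\ref{attach}. The result is a Liouville cobordism $X$ from $(Y,\xi)$, with a complex volume form on the whole part attached along $O_0$.

Define
\[
M'=\Bigl(M\setminus\bigcup_{j\geq1}\operatorname{int}U_{P'_j}\Bigr)\cup\bigcup_{j\geq1}S^3\times D^2 ,
\]
and let $M^\circ=M'\setminus\operatorname{int}U_{P_0'}$. Smoothly, $X$ is obtained from $Y\times[0,1]$ by attaching $M^\circ\times[-\delta,\delta]$ along $S^4\times[-\delta,\delta]$, and then all the collections $K_+$ on one side and all the collections $K_-$ on the other.

The manifold $M'$ is the result of surgery on the loops $\gamma_j$. It is simply connected by Proposition~\ref{wall5}(2), and it is spin because of the complex volume form. Every closed simply connected spin $5$--manifold embeds in $S^6$ \cite{Ba}. Removing a small ball centered on $M'$, we get a proper embedding of $M^\circ$ in $D^5\times[-1,1]$ with boundary $S^4\times\{0\}$. By van Kampen's theorem, the two complementary regions are simply connected.

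By Lemma~\ref{socket}(2) and Lemma~\ref{embed}, the collections $K_\pm$ embed in these regions with simply connected complements. Thus $X\subset W$. By Lemma~\ref{socket}(2) and Lemma~\ref{formal}, the almost-complex structure of $X$ is homotopic to $J|_X$ relative to $Y$.

Each of the two complements meets $\partial_+W$ in one of the disks $D^5\times\{\pm1\}$. Hence $(W\setminus\operatorname{int}X,\partial_+W)$ is $1$--connected. By Theorem~\ref{wall}, the rest of $W$ consists of handles of index at most $4$. We attach them one at a time, using Theorem~\ref{weinstein} and Proposition~\ref{four}.
\end{proof}

\subsection{Constructing Liouville structures}
We can now prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{main}]
Since $W$ is connected and $\partial_+W\neq\emptyset$, it is built on $\partial_-W$ from handles of index at most $5$. Suppose that the union of the first few handles has a Liouville structure in the required homotopy class. After a homotopy relative to $\partial_-W$, the structure $J$ is compatible with it there. Theorem~\ref{weinstein}, Proposition~\ref{four} or Proposition~\ref{five} extends it over the next handle, again in the class of $J$. The theorem follows by induction.
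\end{proof}

\begin{proof}[Proof of Corollary~\ref{domains}]
The first Chern class of a symplectic form is an integral lift of $w_2$. Conversely, if $w_2$ has an integral lift, then the manifold is almost-complex, and Theorem~\ref{main} applies with $\partial_-W=\emptyset$.
\end{proof}

\end{document}
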